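\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Problem}[Theorem]{Problem}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\pcr}{\operatorname{pcr}}
\newcommand{\ocr}{\operatorname{ocr}}
\newcommand{\iocr}{\operatorname{iocr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[A quantitative Hanani--Tutte theorem]{A quantitative Hanani--Tutte theorem and odd crossings in drawings of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pach and T\'oth proved that a graph which can be drawn in the plane with only $k$ pairs of edges crossing an odd number of times has crossing number at most $2k^2$, and they asked whether a linear bound holds. We prove that the largest possible crossing number lies between $ck\log k$ and $k\exp(C\sqrt{\log k\log\log k})$. Thus the answer is negative, although the correct exponent is one. As an application, the exponent $3/2$ in the known bound for the crossing number in terms of the pair crossing number drops to $1+o(1)$. We also determine the order of the least odd crossing number of a cubic expander.
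\end{abstract}

\maketitle

\section{Introduction}

All graphs considered here are finite, and all curves are polygonal. A \emph{graph} has no loops or parallel edges, whereas a \emph{multigraph} may have both. A \emph{drawing} of a graph $G$ represents the vertices by distinct points of the plane and the edges by simple arcs. We require that no arc contains a vertex in its interior, that two arcs have finitely many interior points in common, each of them a crossing, and that no three arcs cross at one point. Two edges are \emph{independent} if they have no common vertex, and they form an \emph{odd pair} if they cross an odd number of times.

Minimize over all drawings of $G$ the number of crossings, of crossing pairs of edges, of odd pairs, and of independent odd pairs. The results are the \emph{crossing number} $\crn(G)$, the \emph{pair crossing number} $\pcr(G)$, the \emph{odd crossing number} $\ocr(G)$ and the \emph{independent odd crossing number} $\iocr(G)$. Clearly
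\[
\iocr(G)\le\ocr(G)\le\pcr(G)\le\crn(G).
\]
By a classical theorem, the four numbers vanish simultaneously.

\begin{Theorem}[Hanani \cite{Han}, Tutte \cite{Tut}]
If $\iocr(G)=0$, then $G$ is planar.
\end{Theorem}

The quantitative form of this statement concerns the function
\[
\Phi(k)=\max\{\crn(G)\mid \ocr(G)\le k\}.
\]
Pach and T\'oth \cite{PT1,PT2} asked whether $\ocr$ and $\crn$ always agree and, if not, whether $\Phi(k)=O(k)$. See \cite{Sch} for the history. The strongest earlier results known to us are these.

\begin{Theorem}\label{known}
\begin{enumerate}
\item {\rm (Pach--T\'oth \cite{PT1})} $\Phi(k)\le 2k^2$.
\item {\rm (Pelsmajer--Schaefer--\v Stefankovi\v c \cite{PSS}, T\'oth \cite{To1})} There are graphs with $\ocr(G)<\crn(G)$, and even nonplanar graphs with $\ocr(G)\le0.855\pcr(G)$.
\item {\rm (Sol\'e Pi \cite{SP})} $\crn(G)=O(\pcr(G)^{3/2})$.
\end{enumerate}
\end{Theorem}

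Part (3) followed a series of weaker bounds \cite{Val,To1,To2,Mat}. Kolman and Matou\v sek \cite{KM} also bounded $\crn$ in terms of $\pcr$ up to a polylogarithmic factor, but with an additive term $\sum_v\deg(v)^2$, which can be far larger than the crossing number.

We determine $\Phi(k)$ up to a factor $k^{o(1)}$ and answer the question on linearity. The upper bound requires no assumption on the size or the degrees of the graph.

\begin{Theorem}\label{upper}
There is a constant $C$ such that, for every $k\ge3$ and every graph $G$ with $\ocr(G)\le k$,
\[
\crn(G)\le k\exp\bigl(C\sqrt{\log k\log\log k}\bigr).
\]
\end{Theorem}

For a set $X$ of vertices, let $\partial X$ be the set of edges with exactly one end in $X$. A graph on $n$ vertices is an \emph{$h$-expander} if $|\partial X|\ge h|X|$ whenever $|X|\le n/2$.

\begin{Theorem}\label{lower}
There is a constant $c>0$ with the following property. For every sufficiently large $\ell\equiv2\pmod4$, there is a cubic $\frac1{1280}$-expander $G$ on $n=\ell\,2^{(\ell+2)/4}$ vertices such that
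\[
\ocr(G)\le\frac{5n^2}{\ell}=O\Bigl(\frac{n^2}{\log n}\Bigr)
\qquad\text{and}\qquad \crn(G)\ge cn^2 .
\]
\end{Theorem}

Together the two theorems give the growth of $\Phi$.

\begin{Corollary}\label{corPhi}
There are constants $c,C>0$ such that, for all large $k$,
\[
ck\log k\le\Phi(k)\le k\exp\bigl(C\sqrt{\log k\log\log k}\bigr).
\]
In particular, $\crn$ is not bounded by any constant multiple of $\ocr$.
\end{Corollary}

Since $\ocr\le\pcr$, Theorem \ref{upper} also improves Theorem \ref{known} (3).

\begin{Corollary}\label{corpcr}
If $\pcr(G)\le k$, then $\crn(G)\le k^{1+o(1)}$ as $k\to\infty$.
\end{Corollary}

Among expanders, the saving of a factor $\log n$ in Theorem \ref{lower} is the largest possible. The known flow arguments \cite{Lei,KM,PT3} give only the lower bound of order $n^2/\log^2n$.

\begin{Theorem}\label{sharp}
For every $h>0$ there is $c_h>0$ such that every cubic $h$-expander $G$ with sufficiently many vertices $n$ satisfies $\iocr(G)\ge c_hn^2/\log n$.
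\end{Theorem}

Part of our argument resembles the treatment of the Conway--Gordon theorem \cite{CG} by Morishita and Nikkuni \cite{MN}. They add up the Conway--Gordon parity over all copies of $K_6$ in $K_n$. They then carry the resulting lower bound for a sum of squared linking numbers from triangles over to long cycles, and extract a single link by averaging. We use none of their formulas, but we also sum a parity, one dimension lower. The parity is that of van Kampen for $K_{3,3}$, and the copies are built from long random walks. The summation bounds from below the probability that two walks meet or cross oddly. From this quadratic bound we extract a vertex to which everything can be routed with small mean square congestion. In Section 5 the same summation bounds a mean square of linking numbers, a formulation modelled on \cite{MN}.

Several other ideas are borrowed. Averaging over graphs routed through $G$ goes back to Leighton \cite{Lei}, and was applied to pair and odd crossings in \cite{KM,PT3}. The contraction of a drawing to a single vertex is from \cite{PSS}. Routings with small mean square congestion appear in the crossing number algorithm of Chuzhoy and Tan \cite{CT}. Our iteration is modelled on \cite{AKPW,GRST}. The construction for Theorem \ref{lower} combines expanding abelian covers, as in \cite{ACKM}, with the counting argument for isotropic codes in \cite{CRSS}.

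Section 2 treats the case of Theorem \ref{upper} in which the graph expands with respect to given vertex weights. Section 3 deduces the general case and Corollary \ref{corpcr}. Theorem \ref{lower} and Corollary \ref{corPhi} are proved in Section 4, and Theorem \ref{sharp} in Section 5.

\section{Proof of Theorem \ref{upper}: Expanding case}

Let $G$ be a multigraph. A \emph{form} on $G$ is an alternating bilinear form $M$ on $\F^{E(G)}$. Thus $M$ is symmetric and $M(x,x)=0$ for all $x$. We call $\{e,f\}$ an \emph{odd pair} of $M$ if $M(e,f)=1$. As an argument of $M$, a walk stands for the sum of the edges it traverses. We write $f\in P$ if the walk $P$ traverses $f$, and we say that two walks \emph{meet} if they share a vertex. A drawing $\D$ defines the form $M_\D$ whose odd pairs are those of $\D$.

We call $M$ \emph{admissible} if the following holds. Let $P_{ij}$ be a walk from $a_i$ to $b_j$ for $1\le i,j\le3$, and suppose that $P_{ij}$ and $P_{i'j'}$ do not meet whenever $i\ne i'$ and $j\ne j'$. Then
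\begin{equation}\label{vk}
\sum M(P_{ij},P_{i'j'})=1,
\end{equation}
where the sum is over these $18$ unordered pairs. Admissibility passes to sub-multigraphs.

The form $M_\D$ is admissible. Indeed, a small perturbation turns the nine walks into a drawing of $K_{3,3}$ without changing the $18$ parities. In any drawing of $K_{3,3}$, the number of crossings between independent edges is odd \cite{vK,Han}.

We need the following theorem of R\"acke. In this formulation it can be found in \cite[\S15.2]{WS}. Parallel edges are handled by treating their number as a capacity and choosing among them uniformly.

\begin{Theorem}[R\"acke \cite{Ra}]\label{racke}
Let $H$ be a connected loopless multigraph on $n\ge2$ vertices. There is a random tree $R$ with vertex set $V(H)$, not necessarily a subgraph of $H$, together with a path $Q_t$ in $H$ joining the ends of each edge $t$ of $R$, such that for every edge $f$ of $H$
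\begin{equation}\label{load}
\E\sum_{t:\,f\in Q_t}|\partial X_t|\le\alpha .
\end{equation}
Here $X_t$ is the vertex set of either component of $R-t$, and $1\le\alpha=O(\log n)$.
\end{Theorem}

For the rest of this section, fix such an $H$ and an admissible form $M$ on $H$ with $\kappa$ odd pairs. Let $\mu$ be a positive function on $V(H)$ of total mass $w$, and put $\bar\mu=\mu/w$. We assume that $H$ is \emph{$(\mu,\gamma)$-expanding} for some $\gamma>0$, which means that
\[
|\partial X|\ge\gamma\mu(X)\qquad\text{whenever }\bar\mu(X)\le1/2 .
\]
We always take $X_t$ to be a side with $\bar\mu(X_t)\le1/2$. In a rooted tree, $W_a$ denotes the path from $a$ to the root. The goal of the section is the next statement.

\begin{Theorem}\label{cluster}
Put $\beta=26\alpha^2/\gamma$. There is a random rooted spanning tree of $H$ such that
\begin{align}
&\sum_a\mu(a)\Pr[f\in W_a]\le\beta\quad\text{for every edge }f,\label{first}\\
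&\sum_{a,b}\mu(a)\mu(b)\Pr[M(W_a,W_b)=1]\le4\beta^2\kappa .\label{second}
\end{align}
\end{Theorem}

Two lemmas prepare the proof. Let $P(a,b,R)$ be the walk obtained by concatenating the paths $Q_t$ along the path of $R$ from $a$ to $b$. Let $P=P(a,b,R)$, where $a,b$ have law $\bar\mu$ and $a,b,R$ are independent. Let $P'=P(a',b',R')$ be an independent copy of $P$. Put
\[
\rho=\frac{2\alpha}{\gamma w},\qquad \tau=\Pr[P\text{ meets }P'] .
\]
Note that $\bar\mu(X)\le\rho|\partial X|$ whenever $\bar\mu(X)\le1/2$.

\begin{Lemma}\label{average}
\begin{enumerate}
\item $\Pr[f\in P]\le\rho$ for every edge $f$.
\item If $\bar\mu(X)\le1/2$, then $P$ visits $X$ with probability at most $2\rho|\partial X|$.
\item For each $\varepsilon\in\F$ we have $\tau+\Pr[M(P,P')\ne\varepsilon]\ge1/18$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Given $R$, the edge $t$ separates $a$ from $b$ with probability at most $2\bar\mu(X_t)\le2|\partial X_t|/(\gamma w)$. So (1) follows from \eqref{load}. A walk that visits $X$ either starts in $X$ or uses an edge of $\partial X$, and this gives (2).

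For (3), choose six vertices $a_i,b_j$ with law $\bar\mu$ and nine trees $R_{ij}$, all independently. Put $P_{ij}=P(a_i,b_j,R_{ij})$. Each of the $18$ pairs in \eqref{vk} is distributed as $(P,P')$. Since $18\varepsilon=0$ in $\F$, in every outcome one of these pairs meets or has a value different from $\varepsilon$. Now take expectations.
\end{proof}

\begin{Lemma}\label{coalesce}
Let $o$ be a vertex. Suppose that we can simultaneously send $\mu(a)$ units of flow from each vertex $a$ to $o$, with at most $g(f)$ units passing through each edge $f$. Then there is a random spanning tree rooted at $o$ such that $\sum_a\mu(a)\Pr[f\in W_a]\le g(f)$ for every $f$, and
\[
\sum_{a,b}\mu(a)\mu(b)\Pr[M(W_a,W_b)=1]\le2\sum_{(f,f'):\,M(f,f')=1}g(f)g(f') .
\]
\end{Lemma}

\begin{proof}
Cancel opposite flows and directed cycles, so that the flow is acyclic. Every vertex $x\ne o$ has positive outflow. Let each such $x$ independently choose one outgoing edge, with probability proportional to its flow. The chosen edges form a spanning tree rooted at $o$. By induction along the acyclic order, $\sum_a\mu(a)\Pr[x\in W_a]$ equals $\mu(x)$ plus the inflow of $x$, which is the outflow of $x$. Hence $\sum_a\mu(a)\Pr[f\in W_a]$ equals the flow on $f$, which proves the first assertion.

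Fix $a$ and $b$, and let $y$ be the first common vertex of $W_a$ and $W_b$. Write $W_a=A+W_y$ and $W_b=B+W_y$. Since $M(W_y,W_y)=0$, we have
\[
M(W_a,W_b)=M(A,W_b)+M(W_y,B).
\]
So if $M(W_a,W_b)=1$, there are edges $f,f'$ with $M(f,f')=1$ such that either $f\in A$ and $f'\in W_b$, or $f\in W_a$ and $f'\in B$.

Expose $W_b$ first. The path $A$ uses only choices at vertices outside $W_b$. It therefore has the law of an independent copy of $W_a$, stopped on reaching $W_b$. Thus
\[
\Pr[f\in A,\ f'\in W_b]\le\Pr[f\in W_a]\Pr[f'\in W_b].
\]
The other event has the same bound by symmetry. Multiply by $\mu(a)\mu(b)$, sum, and use the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cluster}]
Given a vertex $o$, send $\mu(a)$ units from each $a$ along $P(a,o,R)$, and average over $R$. The mass that $t$ separates from $o$ is $\mu(X_t)$ if $o\notin X_t$, and is at most $w$ otherwise. Hence Lemma \ref{coalesce} applies with
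\begin{equation}\label{go}
g_o(f)=w\,\E\sum_{t:\,f\in Q_t}\bigl(\mathbf 1[o\in X_t]+\bar\mu(X_t)\bigr).
\end{equation}
We choose $o$ at random and then use the tree of that lemma. There are two cases.

First suppose that $\kappa\rho^2\ge1/72$. Choose $o$ with law $\bar\mu$. By \eqref{load}, the mean of $g_o(f)$ is at most $2\alpha/\gamma\le\beta$, which gives \eqref{first}. The left side of \eqref{second} is at most
\[
w^2=\frac{4\alpha^2}{\gamma^2\rho^2}\le\frac{288\alpha^2\kappa}{\gamma^2}\le\beta^2\kappa .
\]

Next suppose that $\kappa\rho^2<1/72$. By Lemma \ref{average} (1), we have $\Pr[M(P,P')=1]\le2\kappa\rho^2<1/36$. So $\tau>1/36$ by Lemma \ref{average} (3). Let $\nu$ be the law of the first vertex of $P$ that lies on $P'$, conditioned on the event that the two walks meet. If this vertex is in $X$, then both walks visit $X$. By independence and Lemma \ref{average} (2),
\[
\nu(X)\le36\,(2\rho|\partial X|)^2\qquad\text{whenever }\bar\mu(X)\le1/2 .
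\]
Choose $o$ with law $\nu$. Minkowski's inequality in $L^2(\nu)$, applied to \eqref{go}, gives
\[
\bigl(\E_o\,g_o(f)^2\bigr)^{1/2}
\le w\,\E\sum_{t:\,f\in Q_t}\bigl(\sqrt{\nu(X_t)}+\bar\mu(X_t)\bigr)
\le13w\rho\alpha=\beta .
\]
This implies \eqref{first}. By the Cauchy--Schwarz inequality it also implies $\E_o\,g_o(f)g_o(f')\le\beta^2$. There are $2\kappa$ ordered odd pairs, so Lemma \ref{coalesce} yields \eqref{second}.
\end{proof}

\section{Proof of Theorem \ref{upper}: General case}

We first explain how a spanning tree produces a drawing. For a spanning tree $T$ and an edge $e\notin T$, let $z_e$ be the unique cycle in $T+e$.

\begin{Lemma}\label{chords}
Let $\D$ be a drawing of a connected graph $G$, and let $T$ be a spanning tree. Then $\crn(G)$ is at most the number of pairs $\{e,e'\}$ of edges outside $T$ with $M_\D(z_e,z_{e'})=1$.
\end{Lemma}

\begin{proof}
Thicken the vertices of $\D$ to disks and the edges to thin bands. This gives a surface $\Sigma$ immersed in the plane, with one overlap of bands for each crossing of $\D$. Represent $z_e$ and $z_{e'}$ by transverse closed curves in $\Sigma$, each running once along the bands of its edges. Their images in the plane cross an even number of times. The crossings due to overlaps of bands contribute $M_\D(z_e,z_{e'})$ modulo $2$. Hence this value is the intersection number of the two curves in $\Sigma$, modulo $2$.

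The vertex disks and the bands of $T$ form a disk $\Delta\subset\Sigma$. The intersection number is odd exactly when the ends of the bands $e$ and $e'$ alternate on the boundary of $\Delta$. Now embed $\Delta$ in the sphere, and draw the edges outside $T$ as chords of the complementary disk. Two chords cross once if their ends alternate, and otherwise not at all.
\end{proof}

We build $T$ by successive contractions. Let $M$ be a form on a multigraph $G$, and let $F$ be a spanning forest with a root in each component. Let $W_a$ be the path in $F$ from $a$ to its root. For an edge $e=ab$ outside $F$, put $\hat e=W_a+e+W_b$. This is a walk between roots. If $e$ is a loop, then $\hat e=e$ in $\F^{E(G)}$. Define a form on the contracted multigraph $G/F$ by
\[
(M/F)(e,e')=M(\hat e,\hat e').
\]
Replacing each $e$ by $\hat e$ turns a walk in $G/F$ into a walk in $G$ between the corresponding roots. It visits only those components of $F$ that the original walk visits. So walks that do not meet give walks that do not meet, and $M/F$ is admissible whenever $M$ is.

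Fix $0<\theta<1$. Give each loop the weight $u(e)=\theta$ and each other edge the weight $u(e)=1$, and put
\[
\Psi(G,M)=\sum_{\{e,e'\}\text{ odd}}u(e)u(e').
\]

\begin{Lemma}\label{step}
Let $M$ be an admissible form on a connected multigraph $G$ with $n\ge2$ vertices and $m$ edges that are not loops. There is a rooted spanning forest $F$ such that $G/F$ has at most $\theta m$ edges that are not loops, and
\[
\Psi(G/F,M/F)\le C_0(\log n)^6\,\Psi(G,M),
\]
where $C_0$ is an absolute constant.
\end{Lemma}

\begin{proof}
Given a partition of $V(G)$, put $u'(e)=1$ if $e$ joins different parts and $u'(e)=\theta$ otherwise. Let $\mu(x)$ be the sum of $u'(e)$ over the non-loop edges at $x$. Then $\mu$ is positive, and it can only increase when the partition is refined. For a part $S$, let $H_S$ be the sub-multigraph induced on $S$, with the loops deleted. Put $\gamma=1/(4\log_2n)$.

Start from the partition with one part. As long as some $H_S$ is not $(\mu,\gamma)$-expanding, split $S$ along a cut that violates the condition. This cut has fewer than $\gamma\mu(Y)$ edges, where $Y$ may be either of the two new parts. We take for $Y$ a part with at most $|S|/2$ vertices. Each vertex belongs to such a $Y$ at most $\log_2n$ times. Let $m'$ be the final number of edges between different parts, and from now on let $u'$ and $\mu$ refer to the final partition. Then
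\[
m'\le\gamma\log_2n\cdot\mu(V(G))\le\tfrac14(2m'+2\theta m),
\]
so that $m'\le\theta m$. Every $H_S$ is now $(\mu,\gamma)$-expanding, and in particular connected.

In each $H_S$ with at least two vertices, choose the random tree of Theorem \ref{cluster}, independently for different $S$. We may use a common value $1\le\beta=O((\log n)^3)$. These trees and the remaining single vertices form $F$. The weights in $G/F$ are the numbers $u'(e)\le u(e)$.

Expand $M(\hat e,\hat e')$ bilinearly. If it equals $1$, then one of the terms $M(e,e')$, $M(e,W_b)$, $M(W_a,e')$, $M(W_a,W_b)$ equals $1$. Here $a$ and $b$ are ends of $e$ and $e'$, and the ends of loops can be omitted. Writing $\Psi=\Psi(G,M)$, we obtain
\begin{align*}
\E\,\Psi(G/F,M/F)\le\Psi&+\sum_{e,b}u(e)\mu(b)\Pr[M(e,W_b)=1]\\
&+\frac12\sum_{a,b}\mu(a)\mu(b)\Pr[M(W_a,W_b)=1].
\end{align*}
Every edge $f$ of $F$ has $u(f)=1$. So by \eqref{first}, the second term is at most $2\beta\Psi$.

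Consider the third term. By \eqref{second}, the pairs $a,b$ in a common part $S$ contribute at most $2\beta^2$ times the number of odd pairs inside $H_S$. If $a$ and $b$ are in different parts, then $W_a$ and $W_b$ are independent. By \eqref{first}, all such pairs together contribute at most $\beta^2$ times the number of odd pairs with edges in two different multigraphs $H_S$. Hence the third term is at most $2\beta^2\Psi$. The expectation is therefore at most $5\beta^2\Psi$, and some outcome $F$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper} and Corollary \ref{corpcr}]
Take a drawing $\D$ of $G$ with at most $k$ odd pairs. Let $G_0$ be a component of $G$, containing $k_0$ of these pairs. Call an edge of $G_0$ \emph{even} if it is in none of the $k_0$ pairs, and contract a maximal forest of even edges. The odd pairs do not change, and the other even edges become loops. We obtain an admissible form with $\Psi\le k_0$ on a connected multigraph with at most $2k$ non-loop edges. This multigraph has at most $2k+1$ vertices.

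Put $s=\sqrt{\log k\log\log k}$ and $\theta=e^{-s}$. After at most $1+s^{-1}\log(2k)$ applications of Lemma \ref{step}, only loops remain. Each application multiplies $\Psi$ by at most $\exp(O(\log\log k))$. Thus the final value of $\Psi$ is at most $k_0e^{O(s)}$.

The contracted edges form a spanning tree $T$ of $G_0$. A remaining edge $e$ represents a closed walk in $G_0$ that consists of $e$ and edges of $T$. Modulo $2$ this walk is $z_e$. Hence the final value of $\Psi$ is $\theta^2$ times the number of pairs in Lemma \ref{chords}, and
\[
\crn(G_0)\le\theta^{-2}k_0e^{O(s)}=k_0e^{O(s)} .
\]
Summing over the components proves the theorem. The corollary follows from $\ocr(G)\le\pcr(G)$.
\end{proof}

\section{Proof of Theorem \ref{lower}}

Let $Z(G)\subset\F^{E(G)}$ be the cycle space of a graph $G$. We shall find a covering graph whose cycles all project into an isotropic subspace for the crossing form of the base. Most odd pairs can then be removed by the standard finger moves, which we recall first.

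For linear functionals $\xi,\eta$, put $(\xi\wedge\eta)(x,y)=\xi(x)\eta(y)+\xi(y)\eta(x)$. Let $e^*$ be the coordinate functional of an edge $e$, and put $\delta v=\sum_{e\ni v}e^*$. A self-crossing of an edge can be smoothed so that the edge stays connected, and this does not affect its crossings with other edges. We may therefore allow self-crossings temporarily.

\begin{Lemma}\label{finger}
Let $\D$ be a drawing of $G$, and let $N$ be a form on $G$ that vanishes on $Z(G)\times Z(G)$. Then some drawing $\D'$ satisfies $M_{\D'}=M_\D+N$.
\end{Lemma}

\begin{proof}
The functionals $\delta v$ span the annihilator of $Z(G)$. Extend a basis of this annihilator to a basis of the dual of $\F^{E(G)}$, and expand $N$ in wedges of basis elements. The added elements restrict to a basis of the dual of $Z(G)$, so no wedge of two of them occurs. Hence $N$ is a sum of forms $e^*\wedge\delta v$.

To add one such form, join the arc $e$ by a thin band to a small circle around $v$. The two sides of the band cross each edge an even number of times. The circle crosses each edge at $v$ once and crosses no other edge.
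\end{proof}

A random cubic graph has second adjacency eigenvalue at most $2\sqrt2+o(1)$ with probability tending to one \cite{Fri,Bor}, and $3-2\sqrt2>1/6$. So for every large $\ell\equiv2\pmod4$, there is a connected cubic graph $B$ on $\ell$ vertices such that
\begin{equation}\label{gap}
\sum_v(y(v)-\bar y)^2\le6\sum_{uv\in E(B)}(y(u)-y(v))^2
\end{equation}
for every real function $y$ on $V(B)$, where $\bar y$ is its mean. Put $r=(\ell+2)/4$ and $Z=Z(B)$. Then $\dim Z=2r$, and $B$ has $m=3\ell/2<6r$ edges. Fix a drawing $\D$ of $B$ and a spanning tree. Let $e_1,\dots,e_{2r}$ be the edges outside the tree.

\begin{Lemma}\label{lagr}
There are $s_1,\dots,s_r\in\F$ and a subspace $\Lambda\subset Z$ of dimension $r$ with the following properties.
\begin{enumerate}
\item The form $N=M_\D+\sum_is_i\,e_{2i-1}^*\wedge e_{2i}^*$ vanishes on $\Lambda\times\Lambda$.
\item If $J\subset E(B)$ and the functional $z\mapsto|z\cap J|\bmod2$ vanishes on $\Lambda$ but not on $Z$, then $|J|>3\ell/100$.
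\end{enumerate}
\end{Lemma}

\begin{proof}
Consider the Pfaffian of $N$ in the basis $z_{e_1},\dots,z_{e_{2r}}$ of $Z$. It is a multilinear polynomial in the $s_i$, in which $s_1\cdots s_r$ has coefficient $1$. So it is nonzero at some point of $\F^r$, and we fix such a point. Then $N$ is nondegenerate on $Z$.

Choose $\Lambda$ uniformly among the isotropic subspaces of dimension $r$. Every nonzero functional on $Z$ is $N(z,\cdot)$ for a unique $z\ne0$, and it vanishes on $\Lambda$ exactly when $z\in\Lambda$. The symplectic group is transitive on nonzero vectors, so this has probability $(2^r-1)/(2^{2r}-1)<2^{-r}$. The binary entropy of $1/50$ is less than $1/6$. Hence there are at most $2^{m/6}<2^r$ sets $J$ with $|J|\le m/50=3\ell/100$, and the union bound gives (2).
\end{proof}

Put $A=Z/\Lambda$ and $q=|A|=2^r$. Define a linear map $\varphi\colon\F^{E(B)}\to A$ by sending the tree edges to $0$ and $e_i$ to the class of $z_{e_i}$. On $Z$ it is the quotient map. Let $G$ have vertex set $V(B)\times A$, with $(u,a)$ joined to $(v,a+\varphi(uv))$ for every edge $uv$ of $B$ and every $a\in A$. This is a cubic graph on $n=\ell q$ vertices. Let $p\colon G\to B$ be the covering map.

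\begin{Lemma}\label{expand}
The graph $G$ is a $\frac1{1280}$-expander.
\end{Lemma}

\begin{proof}
For a character $\chi\colon A\to\{\pm1\}$ and a real function $g$ on $V(B)$, put
\[
\mathcal E_\chi(g)=\sum_{uv\in E(B)}\bigl(g(u)-\chi(\varphi(uv))g(v)\bigr)^2 .
\]
We claim that $\sum_vg(v)^2\le640\,\mathcal E_\chi(g)$ if $\chi$ is nontrivial.

Write $g=\sigma y$ with $y=|g|$ and $\sigma(v)=\pm1$, and abbreviate $\mathcal E=\mathcal E_\chi(g)$. By \eqref{gap}, we have $\sum_v(y(v)-\bar y)^2\le6\mathcal E$. Let $J$ be the set of edges $uv$ with $\sigma(u)\sigma(v)\chi(\varphi(uv))=-1$. Then $(-1)^{|z\cap J|}=\chi(\varphi(z))$ for $z\in Z$, so $|J|>3\ell/100$ by Lemma \ref{lagr}. An edge $uv\in J$ contributes at least $y(u)^2+y(v)^2$ to $\mathcal E$. Sum the inequality $\bar y^2\le2y(u)^2+2(y(u)-\bar y)^2$ over both ends of all edges of $J$. Since $B$ is cubic, this gives $2|J|\bar y^2\le2\mathcal E+36\mathcal E$. Therefore
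\[
\sum_vg(v)^2=\ell\bar y^2+\sum_v(y(v)-\bar y)^2\le\Bigl(\frac{1900}3+6\Bigr)\mathcal E\le640\,\mathcal E ,
\]
as claimed.

Now let $\psi$ be a real function on $V(G)$ with mean zero, and expand $\psi(v,a)=\sum_\chi g_\chi(v)\chi(a)$. The coefficient of the trivial character has mean zero, so \eqref{gap} applies to it. By orthogonality of characters,
\[
\sum_x\psi(x)^2=q\sum_{\chi,v}g_\chi(v)^2\le640\,q\sum_\chi\mathcal E_\chi(g_\chi)=640\sum_{xx'\in E(G)}(\psi(x)-\psi(x'))^2 .
\]
Taking $\psi=\mathbf 1_X-|X|/n$ gives $|X|(1-|X|/n)\le640|\partial X|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Compose $p$ with the drawing $\D$, and perturb the result slightly to a drawing $\widetilde\D$ of $G$. If $p(e)$ and $p(e')$ are independent, then $M_{\widetilde\D}(e,e')=M_\D(p(e),p(e'))$.

For an edge $e$ of $G$, the element $\varphi(p(e))$ is the sum of the $A$-coordinates of the ends of $e$. Summing over the edges of any $z\in Z(G)$ gives $\varphi(p(z))=0$, so $p(z)\in\Lambda$. Thus the form $p^*N$ vanishes on $Z(G)\times Z(G)$. By Lemma \ref{finger}, some drawing of $G$ has the form $M_{\widetilde\D}+p^*N$. In this drawing, a pair of edges can be odd only if their images share a vertex or form one of the pairs $\{e_{2i-1},e_{2i}\}$. Consequently
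\[
\ocr(G)\le\ell\binom{3q}2+rq^2\le5\ell q^2=\frac{5n^2}\ell .
\]

Let $b(G)$ be the least value of $|\partial X|$ with $n/3\le|X|\le2n/3$. Every graph satisfies
\begin{equation}\label{bis}
b(G)^2=O\Bigl(\crn(G)+\sum_v\deg(v)^2\Bigr)
\end{equation}
by \cite{Lei,PSSz}. Lemma \ref{expand} gives $b(G)\ge n/3840$. Hence $\crn(G)\ge cn^2$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corPhi}]
The upper bound is Theorem \ref{upper}. For the lower bound, put $k_\ell=5n^2/\ell=5\ell\,2^{(\ell+2)/2}$, and take the largest $\ell\equiv2\pmod4$ with $k_\ell\le k$. Since $k_{\ell+4}\le8k_\ell$, we have $k_\ell\ge k/8$, and $\ell$ has order $\log k$. Theorem \ref{lower} gives $\Phi(k)\ge cn^2=c\ell k_\ell/5\ge c\ell k/40$.
\end{proof}

\begin{Remark}
Pach and T\'oth \cite{PT3} proved that \eqref{bis} remains true with $\ocr$ in place of $\crn$ if the right side is multiplied by $\log^2n$. Theorem \ref{lower} shows that a factor of order at least $\log n$ is necessary.
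\end{Remark}

\section{Applications to expanders}

We return to Lemma \ref{average} in order to prove Theorem \ref{sharp}. Let $G$ be a cubic $h$-expander with $n$ vertices and $m=3n/2$ edges, and fix a drawing $\D$. Let $M$ agree with $M_\D$ on independent pairs of edges and vanish on all other pairs. This form is admissible, because \eqref{vk} involves only independent pairs. Let $\kappa$ be its number of odd pairs.

We use the notation of Section 2 with $\mu\equiv1$ and $\gamma=h$, and we allow constants to depend on $h$. Since $h\le3$, we have $1/m\le\rho=O(\log n/n)$. A given vertex lies on $P$ with probability at most $6\rho$, so $\tau\le36n\rho^2=o(1)$. Let $uv$ be a uniformly random oriented edge, independent of the other choices. For every function $g\colon V(G)\to\F$, expansion gives
\begin{equation}\label{poin}
\Pr[g(a)\ne g(b)]\le\frac3h\Pr[g(u)\ne g(v)] .
\end{equation}

For a closed walk $C$ and a vertex $x$ not on $C$, let $g_C(x)$ be the winding number of $C$ about $x$, modulo $2$. Put $g_C(x)=0$ if $x$ is on $C$. Let $\lk(C;x,y)$ be $1$ if $g_C(x)\ne g_C(y)$, and $0$ otherwise. For $x,y$ not on $C$, this is the linking number modulo $2$ of $C$ with the $0$-sphere $\{x,y\}$. It equals $M(C,Q)$ for any walk $Q$ from $x$ to $y$ that does not meet $C$.

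Let $\widetilde R$ be a further independent copy of $R$, and consider the random closed walks
\[
C_1=P(a,b,R)+P(b,a,\widetilde R),\qquad C_2=P(a,u,R)+uv+P(v,a,R).
\]
Both are independent of $P'$, and each meets $P'$ with probability at most $2\tau$. Put $L_i=\E\,\lk(C_i;a',b')^2$. The next inequality plays the role of the lower bound for the sum of squared linking numbers in \cite{MN}.

\begin{Lemma}\label{meansq}
We have $\displaystyle L_1+\frac6h\Bigl(L_2+\frac{2\kappa\rho}m\Bigr)\ge\frac1{36}-o(1)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{average} (3), each of the two values of $M(P,P')$ has probability at least $1/18-\tau$. So if all six variables $a,b,R,a',b',R'$ are resampled, the value changes with probability at least $1/18-\tau$. Let $p_R$ and $p_b$ be the probabilities of a change when only $R$, or only $b$, is resampled. Resampling one variable at a time and using symmetry, we get
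\[
1/18-\tau\le2p_R+4p_b .
\]

We have $p_R=\Pr[M(C_1,P')=1]\le L_1+2\tau$. Next apply \eqref{poin} to the function $x\mapsto M(P(a,x,R),P')$, with $a$, $R$ and $P'$ fixed. Its values at $u$ and $v$ differ by $M(C_2,P')+M(uv,P')$. Since $\Pr[M(uv,P')=1]\le2\kappa\rho/m$, we obtain
\[
p_b\le\frac3h\Bigl(L_2+2\tau+\frac{2\kappa\rho}m\Bigr).
\]
The lemma follows because $\tau=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
A given edge lies on $C_i$ with probability at most $3\rho$, and a given vertex with probability at most $12\rho$. Let $xy$ be a uniformly random edge, independent of $C_i$. If $g_{C_i}(x)\ne g_{C_i}(y)$, then either $x$ or $y$ is on $C_i$, or $M(C_i,xy)=1$. Applying \eqref{poin} to $g_{C_i}$, we find
\[
L_i\le\frac3h\Bigl(24\rho+\frac{6\kappa\rho}m\Bigr)\qquad(i=1,2).
\]
By Lemma \ref{meansq}, the quantity $\kappa\rho/m$ is bounded below by a positive constant for large $n$. Hence $\kappa\ge c_hn^2/\log n$.
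\end{proof}

Theorems \ref{lower} and \ref{sharp} show that the ratio $\crn/\ocr$ on cubic $h$-expanders is $O(\log n)$, and that this order is attained for $h=1/1280$. For arbitrary graphs a factor $k^{o(1)}$ still separates the two bounds of Corollary \ref{corPhi}. Our results also do not decide whether $\crn$ is linear in $\pcr$.

\begin{Problem}
Is $\Phi(k)=O(k\log k)$? Does Theorem \ref{upper} hold with $\iocr$ in place of $\ocr$?
\end{Problem}

\end{document}
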